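# Tight Revenue Guarantees for Truthful Auctions with Complements and Substitutes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study revenue maximization for $n$ buyers whose valuations are subadditive over independent *needs*, each need being a bundle of at most $k$ items. We compare the optimal Bayesian mechanism with two deterministic dominant-strategy mechanisms: posted bundle prices, and VCG with reserves and entry fees.

For any number of buyers who are subadditive over independent items, the better of the two is a constant-factor approximation. The previous dominant-strategy guarantee for $m$ items was $O(\log\log m)$. For one buyer the factor is constant under arbitrary complementarities, which answers a question of Cai, Devanur, Goldner and McAfee. For many buyers with hypergraph valuations the factor is $O(1+\log\min\{n,k\})$. We prove that this order is optimal among all deterministic truthful mechanisms.

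## 1. Model and results

### 1.1 Model

A seller has a set $M$ of $m$ items and faces $n$ buyers. Buyer $i$ has her own finite set $E_i$ of *needs*. Each need $e$ has a public nonempty bundle $T_e\subseteq M$ and a private signal $t_e$. All signals are independent and, as in [8, 14], have finite support. The *rank* is $k=\max_e|T_e|$.

A bundle $S$ satisfies the needs $E_i(S)=\{e\in E_i:T_e\subseteq S\}$. With $t_i=(t_e)_{e\in E_i}$, its value to buyer $i$ is
$$v_i(t_i,S)=f_i(t_i,E_i(S)).$$
Here $f_i(t_i,A)$ is monotone and subadditive in $A\subseteq E_i$, vanishes at $A=\emptyset$, and depends only on the signals of the needs in $A$. Write $V_e=f_i(t_i,\{e\})$.

The model contains three standard classes.

- One singleton need per item gives valuations that are *subadditive over independent items* [21, 8].
- Additive $f_i$ gives *positive hypergraph* (PH) valuations with independent hyperedge weights.
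- Taking $f_i(t_i,A)=\max_{C\in\mathcal C}\sum_{e\in A:\,T_e\subseteq C}t_e$, for a downward-closed family $\mathcal C$, gives the model of complements and substitutes of Eden et al. [14].

In the last two cases $f_i$ is *XOS*, meaning a maximum of nonnegative additive functions of $A$.

Let $\mathrm{OPT}$ be the optimal expected revenue of a randomized, Bayesian incentive compatible (BIC), interim individually rational mechanism. We call a mechanism *deterministic truthful* if it is deterministic, dominant-strategy incentive compatible and ex-post individually rational.

### 1.2 Previous results

**One buyer with complements.** Eden et al. [14] showed that the better of selling separately and selling the grand bundle is a $\Theta(d)$-approximation. Their degree $d$ is the largest number of a buyer's hyperedges containing one item, and can be exponential in $m$. Cai, Devanur, Goldner and McAfee [6] obtained an $O(\min\{d,k\})$-approximation in a different model, with proportional complementarities. They closed by raising the question of whether other simple pricing schemes give a constant factor for PH valuations and their generalizations.

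**Many buyers with complements.** Eden et al. posed this case as an open problem, noting that even $d=1$ was open. I know of no later solution.

**Many buyers without complements.** Constant-factor truthful mechanisms are known for additive [22, 7], matroid-constrained additive [11] and XOS buyers [8]. For subadditive buyers, Cai and Zhao [8] obtained $O(\log m)$, which Dütting, Kesselheim and Lucier [13] improved to $O(\log\log m)$.

Cai, Chen and Wu [5] obtained a constant factor at Bayes–Nash equilibria of *non-truthful* simultaneous auctions. Correa and Cristi [12] proved a constant-factor prophet inequality for *welfare*. To my knowledge, $O(\log\log m)$ has remained the best revenue guarantee in dominant strategies.

### 1.3 Two mechanisms

**Posted bundle prices.** Buyers arrive in a fixed order. Buyer $i$ may buy at most one bundle $T_e$, $e\in E_i$, whose items are all unsold. The prices are fixed in advance. Let $\mathrm{POST}$ be the supremum revenue of these mechanisms.

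**VCG with reserves and entry fees.** Fix a nonnegative reserve function $Q(S)$ that is either additive over items or a flat charge on nonempty bundles. Choose disjoint bundles $S_1,\dots,S_n$ maximizing
$$\sum_i\big(v_i(t_i,S_i)-Q(S_i)\big).$$
Let $\Phi_{-i}(R)$ be the maximum of this objective when buyer $i$ is absent and only the items in $R$ are available. Define
$$P_i(S)=Q(S)+\Phi_{-i}(M)-\Phi_{-i}(M\setminus S).$$
The function $P_i$ is nondecreasing, vanishes at $\emptyset$, and depends only on the other buyers' reports $t_{-i}$. The bundle $S_i$ maximizes $v_i(t_i,S)-P_i(S)$.

Buyer $i$ also faces a fee $\phi_i(t_{-i})\ge0$. If $v_i(t_i,S_i)-P_i(S_i)\ge\phi_i$, she receives $S_i$ and pays $P_i(S_i)+\phi_i$. Otherwise she receives and pays nothing, and $S_i$ stays unsold. Let $\mathrm{VCG}$ be the supremum revenue of these mechanisms. Yao [22] introduced such fees for additive buyers.

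In both mechanisms each buyer gets her favorite option from a menu that she cannot influence and that includes leaving. Both are therefore deterministic truthful.

### 1.4 New results

**Theorem 1.** Let $K=\min\{n,k\}$ if $k=1$ or every $f_i(t_i,\cdot)$ is XOS. Otherwise let $K=\min\{n,m\}$. Then
$$\mathrm{OPT}\le(32+6\ln K)\,\mathrm{VCG}+110\,\mathrm{POST},$$
and a mechanism of one of the two forms is a $(142+6\ln K)$-approximation.

The main cases are as follows.

| Setting | Previous truthful guarantee | Theorem 1 |
|---|---|---|
| Many buyers, subadditive over independent items | $O(\log\log m)$ [13] | $142$ |
| One buyer, PH or the model of [14] | $O(d)$ [14] | $142$ |
| Many buyers, PH or the model of [14] | open [14] | $142+6\ln\min\{n,k\}$ |

For one buyer, the mechanism either prices the grand bundle or posts one price per need.

For subadditive buyers, the auction can be replaced by take-it-or-leave-it menus.

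**Theorem 2.** If $k=1$, a deterministic sequential mechanism earns at least $\mathrm{OPT}/325$ by offering each arriving buyer a price for each bundle of unsold items. The prices depend only on her identity and the set of unsold items.

With complements, the logarithm in Theorem 1 is necessary.

**Theorem 3.** For every integer $h\ge55$, there is a PH instance with $n=h^2$, $k<h^3$, $m<h^6$ and degree $d=1$ on which every deterministic truthful mechanism earns at most $12\,\mathrm{OPT}/\ln h$.

Thus, for PH valuations with at most $n$ buyers and rank at most $k$, the worst-case ratio of deterministic truthful mechanisms is
$$\Theta(1+\log\min\{n,k\}).$$
The same holds for distributions over such mechanisms. In particular, they admit no multi-buyer guarantee in terms of $d$ alone.

The last result concerns the maximum of proportional positive hypergraphic (MPPH) valuations of [6], where one signal can affect many hyperedges. That paper proves an $(8k+4)$-approximation for directed rank $k$. Its $\Omega(k)$ lower bound concerns only a proxy for revenue, measured against an upper bound on $\mathrm{OPT}$. We show that the guarantee is in fact nearly optimal.

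**Theorem 4.** For one buyer with MPPH valuations of directed rank $k$, there are instances on which every deterministic truthful mechanism loses a factor $\Omega(k/\log k)$ against $\mathrm{OPT}$.

### 1.5 Method

We use the core–tail approach [19, 2, 21] with ex-ante thresholds [1, 11]. As in [8], a threshold is a sum of a buyer term and item terms. Three further steps make the proof work.

1. We bound the tail by prices that are monotone under inclusion of bundles. Such prices can be implemented even when needs overlap (Lemmas 1 and 2).
2. VCG bundle prices are not additive, so a buyer's utility need not be subadditive. We show that, under any monotone prices, fees and payments still cover the value of all needs but one (Lemma 3).
3. The welfare of rare high values may far exceed all attainable revenue. We cancel it exactly by comparing VCG with and without reserves (Lemma 4).

The proof of Theorem 1 uses no outside result beyond linear programming duality.

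## 2. A benchmark attained by posted prices

To treat the cases of Theorem 1 together, partition $M$ into *zones*. Let $Z(S)$ be the set of zones that $S$ meets. We use one of two partitions.

- **Coarse:** $M$ is a single zone. Put $a=1$ and $b=\min\{n,m\}$.
- **Fine:** each item is a zone. Put $a=k$ and $b=1$. We use this only when $k=1$ or all $f_i$ are XOS.

Each $T_e$ meets at most $a$ zones, and in any allocation at most $b$ buyers receive items from one zone. It suffices to prove Theorem 1 with $K=ab$ for each permitted partition.

Let $B$ be the supremum of $\sum_ep_eq_e$ over nonnegative vectors $(p,q)$ satisfying the following conditions.

1. **Demand:** $q_e\le\Pr[V_e\ge p_e]$ for every $e$.
2. **Capacity:** $\sum_{e\in E_i}q_e\le\frac14$ for every buyer $i$, and $\sum_{e:\,z\in Z(T_e)}q_e\le\frac1{4a}$ for every zone $z$.
3. **Monotonicity:** $p_e\le p_g$ whenever $e,g$ belong to the same buyer and $T_e\subseteq T_g$.

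Call such a pair *feasible*.

**Lemma 1.** $B\le4\,\mathrm{POST}$.

*Proof.* We add a surcharge in the spirit of balanced prices [15]. Fix a feasible pair, and put $r_e=p_eq_e$ and $r=\sum_er_e$. For $e\in E_i$ define
$$c_e=\sum_{g\in E_i}r_g+\sum_{z\in Z(T_e)}\ \sum_{g:\,z\in Z(T_g)}r_g .$$
The capacity conditions give
$$\sum_eq_ec_e\le \frac r4+\frac{ar}{4a}=\frac r2 .$$
Call $e$ *good* if $c_e<p_e$. The other needs have $r_e\le q_ec_e$, so $\sum_{e\text{ good}}r_e\ge r/2$.

Post the price $s_e=(p_e+c_e)/2$ for $T_e$. A buyer purchases only if she gets positive utility. For $e\in E_i$, let $D_e$ be the event that both of the following hold when $i$ arrives:

- no sold bundle meets a zone in $Z(T_e)$;
- every available $T_g$, $g\in E_i$, has $f_i(t_i,E_i(T_g)\setminus\{e\})\le s_g$.

This event is independent of $t_e$.

Suppose that $e$ is good, $D_e$ holds and $V_e\ge p_e$. Then $T_e$ is available and $V_e>s_e$, so $i$ buys some $T_g$. The second condition in $D_e$ forces $T_e\subseteq T_g$, and hence $p_g\ge p_e$.

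In this situation $D_{e'}$ fails for every other $e'\in E_i$, as witnessed by $T_e$. So the events $D_e\cap\{V_e\ge p_e\}$ are disjoint over the good needs of one buyer. Therefore
$$\mathbb E\sum_{g\text{ sold}}p_g\ \ge\sum_{e\text{ good}}r_e\Pr[D_e].$$

If $D_e$ fails, then either $i$ buys something or a sold bundle meets a zone in $Z(T_e)$. In both cases $r_e$ is a summand of $c_g$ for some sold $g$. Therefore
$$\mathbb E\sum_{g\text{ sold}}c_g\ \ge\sum_er_e(1-\Pr[D_e]).$$
The revenue is the average of the two left-hand sides, so it is at least $\frac12\sum_{e\text{ good}}r_e\ge r/4$. ∎

## 3. An upper bound on optimal revenue

### 3.1 High needs and the core

Consider the finite linear program that maximizes $\sum_e\mathbb E[V_e\,y_e(t_e)]$ over functions $y_e$ with values in $[0,1]$, subject to the capacity conditions on $q_e=\mathbb E\,y_e(t_e)$.

Take an optimal solution, with optimal multipliers $\tau_i\ge0$ for buyers and $Q_z\ge0$ for zones. From now on put
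$$Q(S)=\sum_{z\in Z(S)}Q_z,\qquad \theta_e=\tau_i+Q(T_e)\quad(e\in E_i).$$
For either partition, $Q$ and its nonnegative multiples are valid reserve functions.

Using independent coins, declare $e$ *high* with probability $y_e(t_e)$. Let $H$ be the set of high needs. The coins are used only in the analysis. Complementary slackness gives
$$e\in H\Rightarrow V_e\ge\theta_e,\qquad e\notin H\Rightarrow V_e\le\theta_e, \tag{1}$$
and also $\sum_eq_e\theta_e=\frac14\sum_i\tau_i+\frac1{4a}\sum_zQ_z$. The pair $(\theta,q)$ is feasible, so
$$\sum_i\tau_i+\frac1a\sum_zQ_z\le4B. \tag{2}$$

Define the *core profile* $\tilde t$ as follows. If $e\notin H$, put $\tilde t_e=t_e$. If $e\in H$, draw $\tilde t_e$ afresh from the law of $t_e$ conditioned on $e\notin H$. Then $\tilde t$ has independent coordinates and is independent of $H$. Let
$$W=\mathbb E\max_{S_1,\dots,S_n\text{ disjoint}}\sum_iv_i(\tilde t_i,S_i).$$

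### 3.2 The bound

**Lemma 2.** $\mathrm{OPT}\le2W+6B$.

*Proof.* Fix a BIC, interim individually rational mechanism. In the interim, buyer $i$ chooses from a finite menu. An option $o$ consists of a lottery over bundles and a price $p(o)$.

We may assume that all prices are nonnegative. Otherwise, raise all of the buyer's payments equally until her cheapest option is free; this preserves incentives and participation. Add the option of leaving to the menu.

For $e\in E_i$, let $x_e(o)$ be the probability that the bundle drawn from $o$ contains $T_e$. For $w\ge0$, choose an option $o_e(w)$ maximizing $wx_e(o)-p(o)$, and let $\pi_e(w)$ be its price. This is what a buyer who wants only $T_e$, at value $w$, would pay. We have $\pi_e(0)=0$. Comparing the optimality inequalities at two values of $w$ shows that $\pi_e$ is nondecreasing.

*Step 1: comparison with a single-minded buyer.* Let type $t_i$ choose $o$. For every $e\in E_i$ we claim that
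$$p(o)\le2\rho+\pi_e(2V_e),\qquad\text{where }\rho=\mathbb E_{S\sim o}\,f_i(t_i,E_i(S)\setminus\{e\}). \tag{3}$$
This is a one-sided form of the price-discounting argument attributed to Nisan (see [9]).

Put $o'=o_e(2V_e)$, $\delta=p(o)-p(o')$ and $\Delta=V_e(x_e(o)-x_e(o'))$. Type $t_i$ values $o$ at most $\rho+V_ex_e(o)$, and values $o'$ at least $V_ex_e(o')$. Since she chooses $o$, we have $\delta\le\rho+\Delta$. The choice of $o'$ gives $2\Delta\le\delta$. Hence $\delta\le2\rho$, proving (3).

Apply (3) to a high need of buyer $i$ with the largest $V_e$, and let $X_i$ be the sum of $V_g$ over her other high needs. Since
$$f_i(t_i,E_i(S)\setminus H)=f_i(\tilde t_i,E_i(S)\setminus H)\le v_i(\tilde t_i,S),$$
subadditivity gives $\rho\le\mathbb E_{S\sim o}v_i(\tilde t_i,S)+X_i$. If she has no high need, put $X_i=0$ and use participation, which gives $p(o)\le\mathbb E_{S\sim o}v_i(\tilde t_i,S)$.

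Conditional on $t_i$, $\tilde t_i$ and $H\cap E_i$, her actual bundle is distributed according to $o$. The buyers' actual bundles are disjoint. Summing over buyers therefore bounds the mechanism's revenue by
$$2W+2\sum_i\mathbb EX_i+\sum_e\mathbb E\big[\mathbf 1_{e\in H}\,\pi_e(2V_e)\big]. \tag{4}$$

*Step 2: the middle term.* Let $N_i(x)$ count the high needs of buyer $i$ with $V_e\ge x$. Put $\mu_i(x)=\mathbb EN_i(x)$ and $\beta_i=\max_{x\ge0}x\mu_i(x)$.

Price all of buyer $i$'s needs at a maximizing $x$, with quantities $\Pr[e\in H,V_e\ge x]$. This is a feasible pair, so $\sum_i\beta_i\le B$.

We have $X_i=\int_0^\infty(N_i(x)-1)^+dx$. Independence gives
$$\mathbb E(N_i(x)-1)^+\le\mathbb E\binom{N_i(x)}2\le\frac{\mu_i(x)^2}2 .$$
Consequently
$$\mathbb EX_i\le\frac12\int_0^\infty\min\{1/4,\beta_i/x\}^2dx=\frac{\beta_i}4 .$$
The middle term of (4) is at most $B/2$.

*Step 3: rounding to monotone prices.* For $w>0$ define
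$$G_e(w)=\max_o\big(x_e(o)-p(o)/w\big).$$
This function is continuous and nondecreasing, with values in $[0,1]$. Its derivative is $\pi_e(w)/w^2$ except at finitely many points. If $e,g\in E_i$ and $T_e\subseteq T_g$, then $x_e(o)\ge x_g(o)$ for every $o$, so $G_e\ge G_g$.

Draw one uniform $\zeta\in(0,1)$ for all needs. Let $C$ exceed every possible $V_e$, and set
$$\omega_e=\inf\{w>0:G_e(w)\ge\zeta\},\qquad p_e=\min\{\omega_e/6,\,C\},$$
with $\inf\emptyset=\infty$. For every $\zeta$ these prices satisfy monotonicity. With the quantities $\Pr[e\in H,V_e\ge p_e\mid\zeta]$, they form a feasible pair.

On $(0,\infty)$, the variable $\omega_e$ has density $G_e'$. Thus, for every possible value $V$ of $V_e$,
$$\mathbb E_\zeta\big[p_e\mathbf 1_{p_e\le V}\big]=\frac16\int_0^{6V}\frac{\pi_e(w)}w\,dw\ \ge\ \frac{\ln3}6\,\pi_e(2V).$$
Hence the last term of (4) is at most $6B/\ln3\le5.5B$. Adding the three terms proves the lemma. ∎

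## 4. Entry fees under arbitrary monotone prices

Fix a buyer $i$, a set $R\subseteq M$, and nondecreasing prices $P(S)$ for $S\subseteq R$, with $P(\emptyset)=0$. Define her utility and the best entry-fee revenue by
$$u(t_i)=\max_{S\subseteq R}\big(v_i(t_i,S)-P(S)\big),\qquad F=\max_{x\ge0}x\Pr[u(t_i)\ge x].$$

**Lemma 3.** There are a function $Y(t_i)\ge0$ with $\mathbb EY\le2F$ and a need $\kappa(t_i)$ such that, for every $t_i$ and every $S\subseteq R$,
$$f_i(t_i,E_i(S)\setminus\{\kappa\})\le2Y+2P(S).$$
Consequently,
$$f_i(t_i,E_i(S)\setminus H)\le2Y+2P(S)+\tau_i+Q(S). \tag{5}$$

*Proof.* We use a stopping argument in the style of Hoffmann-Jørgensen [17]. Number the buyer's needs $1,\dots,\nu$. For $A\subseteq E_i$ put
$$u_A=\max_{S\subseteq R}\big(f_i(t_i,A\cap E_i(S))-P(S)\big).$$
This lies in $[0,u]$, is nondecreasing in $A$, and depends only on the signals in $A$. For $0\le j\le\nu$ define
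$$U_j^-=u_{\{1,\dots,j\}},\qquad U_j^+=u_{\{j+1,\dots,\nu\}},\qquad Y=\max_j\min\{U_j^-,U_j^+\}.$$

Fix $x>0$. Let $J$ be the first index with $U_J^->x$; it exists exactly when $u>x$. If $Y>x$, then $J$ exists and $U_J^+>x$. The event $\{J=j\}$ is independent of $U_j^+$, so
$$\Pr[Y>x]\le\sum_j\Pr[J=j]\Pr[U_j^+>x]\le\Pr[u>x]^2\le\min\{1,F/x\}^2.$$
Integrating gives $\mathbb EY\le2F$.

Let $\kappa\ge1$ be the first index with $U_\kappa^+\le Y$. It exists because $U_\nu^+=0$. We also have $U_{\kappa-1}^-\le Y$. For $\kappa=1$ this holds because $U_0^-=0$. For $\kappa>1$ it follows from $U_{\kappa-1}^+>Y$ and the definition of $Y$.

Split $E_i(S)\setminus\{\kappa\}$ into the needs before and after $\kappa$. Each part has value at most $Y+P(S)$, so subadditivity gives the first claim.

Finally, if $\kappa\in E_i(S)\setminus H$, then (1) gives $V_\kappa\le\tau_i+Q(T_\kappa)\le\tau_i+Q(S)$. Monotonicity and subadditivity now give (5). ∎

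## 5. Proof of Theorem 1

**Lemma 4.** $\frac38W\le(6+\ln K)\,\mathrm{VCG}+4B$.

*Proof. Step 1: much of the core avoids the high needs.* Choose a welfare-maximizing allocation $(\tilde S_i)$ as a function of $\tilde t$, and let $A_i=E_i(\tilde S_i)$. Call an item *blocked* if it belongs to $T_g$ for some $g\in H$.

If buyer $i$ has a high need, put $A_i'=\emptyset$. Otherwise let $A_i'$ consist of the needs in $A_i$ whose bundles contain no blocked item. We claim that
$$\mathbb E\sum_if_i(\tilde t_i,A_i')\ge\tfrac38W. \tag{6}$$
Condition on $\tilde t$, which does not change the law of $H$. There are three cases.

- *Coarse partition.* The zone capacity gives $\Pr[H=\emptyset]\ge3/4$. On this event $A_i'=A_i$ for all $i$.
- *Fine partition, XOS.* Each $e\in A_i$ lies in $A_i'$ with probability at least $1-\frac14-\frac k{4k}=\frac12$. Take an additive function that is dominated by $f_i(\tilde t_i,\cdot)$ and agrees with it on $A_i$. It shows that at least half the value survives in expectation.
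- *Fine partition, $k=1$.* With probability at least $3/4$, buyer $i$ has no high need. Given this, items are blocked independently, each with probability at most $1/4$. The unblocked set can therefore be coupled to contain a uniformly random subset $U$ of $M$. Every need in $A_i$ is satisfied by $U$ or by $M\setminus U$, and these sets have the same law. By subadditivity, at least half the value survives in conditional expectation.

This proves (6).

*Step 2: the high welfare cancels.* For the true profile $t$ and $\lambda\in[0,1]$, put
$$\Phi(\lambda)=\max_{S_1,\dots,S_n\text{ disjoint}}\sum_i\big(v_i(t_i,S_i)-\lambda Q(S_i)\big).$$
Let $(S_i^\lambda)$ be the allocation chosen by VCG with reserves $\lambda Q$. Write $S_i=S_i^1$, and let
$$\Gamma=\sum_if_i(t_i,E_i(S_i)\cap H).$$

Give each buyer who has a high need the bundles $T_e$ for $e\in E_i(S_i)\cap H$. Give each other buyer the bundles $T_e$ for $e\in A_i'$. This allocation is feasible: each group receives disjoint sets, the first uses only blocked items, and the second uses only unblocked items. Buyers in the second group have $t_i=\tilde t_i$. Hence
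$$\Phi(0)\ge\Gamma+\sum_if_i(\tilde t_i,A_i'). \tag{7}$$

Next, condition on $t_{-i}$ and apply Lemma 3 to the VCG prices $P_i$ with reserves $Q$, obtaining $Y_i$. Subadditivity and (5) give
$$\Phi(1)\le\Gamma+\sum_i\big(2Y_i+2P_i(S_i)+\tau_i\big). \tag{8}$$
The term $Q(S_i)$ in (5) has been canceled by the reserve in the objective.

VCG without fees earns $\mathbb E\sum_iP_i(S_i)$. VCG with the best fee for each $i$ and $t_{-i}$ earns at least $\frac12\mathbb E\sum_iY_i$. Subtracting (8) from (7) and using (6), we obtain
$$\tfrac38W\le\mathbb E[\Phi(0)-\Phi(1)]+6\,\mathrm{VCG}+\sum_i\tau_i. \tag{9}$$

*Step 3: the cost of the reserves.* The function $\Phi$ is a maximum of finitely many affine functions. Except at finitely many $\lambda$,
$$-\Phi'(\lambda)=\sum_iQ(S_i^\lambda)\le b\sum_zQ_z.$$
VCG with reserves $\lambda Q$ and no fees collects at least $\lambda\sum_iQ(S_i^\lambda)$. Thus we also have $\mathbb E[-\Phi'(\lambda)]\le\mathrm{VCG}/\lambda$.

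Use the first bound on $[0,1/K]$ and the second on $[1/K,1]$. Since $K=ab$,
$$\mathbb E[\Phi(0)-\Phi(1)]\le\frac1a\sum_zQ_z+\mathrm{VCG}\cdot\ln K.$$
Substitute this into (9) and apply (2). ∎

Lemmas 2, 4 and 1 now give
$$\mathrm{OPT}\le\tfrac{16}3(6+\ln K)\,\mathrm{VCG}+\tfrac{82}3B\le\big(32+\tfrac{16}3\ln K\big)\mathrm{VCG}+\tfrac{328}3\,\mathrm{POST}.$$
The coefficients sum to strictly less than $142+6\ln K$, so a mechanism with revenue close enough to the larger supremum achieves that ratio. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Use the fine partition, so $a=b=1$ and $Q$ is additive. Since $k=1$, the core valuations $v_i(\tilde t_i,\cdot)$ are monotone and subadditive over items. We use the following published result.

> **Correa–Cristi [12].** Suppose buyers with independent, monotone, subadditive valuations from known finitely supported distributions arrive in a fixed order. For every $\alpha>6$, some online allocation algorithm obtains at least $1/\alpha$ of the expected optimal welfare.

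Define $\Psi_{n+1}\equiv0$ and
$$\Psi_i(R)=\mathbb E\max_{S\subseteq R}\big(v_i(\tilde t_i,S)-Q(S)+\Psi_{i+1}(R\setminus S)\big).$$
This is the optimal online value of core welfare minus reserves, starting from buyer $i$ with items $R$. It is nondecreasing in $R$, and
$$\Psi_1(M)\ge W/\alpha-Q(M). \tag{10}$$

When buyer $i$ arrives and $R$ is unsold, offer the nondecreasing prices
$$P(S)=Q(S)+\Psi_{i+1}(R)-\Psi_{i+1}(R\setminus S),\qquad S\subseteq R.$$
Independently with probability $2/3$, add the best entry fee for these prices to every nonempty bundle. Continuation-value prices have been used for welfare in [3, 12]. Here they are computed from the core types and offered to the true types.

Fix $i$ and $R$, and take $u,F,Y$ from Section 4. Let $S(t_i)$ be the buyer's choice without a fee, and put $N=\mathbb E\,P(S(t_i))$. Her expected payment $\rho_i(R)$ in the mechanism is at least $\frac23F+\frac13N$.

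If she has no high need, then (5) and $Q\le P$ give
$$u(t_i)\le2Y+2P(S(t_i))+\tau_i.$$
This event has probability at least $3/4$, and conditional on it $t_i$ has the law of $\tilde t_i$. Therefore
$$\Psi_i(R)-\Psi_{i+1}(R)=\mathbb E\,u(\tilde t_i)\le\tfrac43(4F+2N)+\tau_i\le8\rho_i(R)+\tau_i.$$

Let $R_i$ be the actual unsold set when $i$ arrives. Whatever her type, she pays at least $\Psi_{i+1}(R_i)-\Psi_{i+1}(R_{i+1})$. Since $R_i$ is independent of $t_i$,
$$\mathbb E\big[\Psi_i(R_i)-\Psi_{i+1}(R_{i+1})\big]\le9\,\mathbb E\rho_i(R_i)+\tau_i.$$
Let $\mathrm{Rev}$ be the mechanism's revenue. Summing over $i$ gives $\Psi_1(M)\le9\,\mathrm{Rev}+\sum_i\tau_i$.

By (10) and (2), $W\le\alpha(9\,\mathrm{Rev}+4B)$. Lemmas 1 and 2 then yield
$$\mathrm{OPT}\le18\alpha\,\mathrm{Rev}+(32\alpha+24)\,\mathrm{POST}.$$
Some fixed outcome of the $n$ fee coins earns at least $\mathrm{Rev}$. The posted-price mechanism also has the required form, with prohibitive prices on bundles that are not offered. Taking $\alpha=6.01$ gives $50\alpha+24<325$. ∎

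This reduction uses the prophet inequality as a black box. The factor $\alpha=4$ recently announced in [18] improves $325$ to $225$.

## 7. Proof of Theorem 3

**The instance.** There are $n=h^2$ buyers and $h$ *projects*. Buyer $i$ has a need $(i,j)$ for each project $j$. Create one item for each unordered pair $\{(i,j),(i',j')\}$ with $i\ne i'$ and $j\ne j'$. Let $T_{ij}$ consist of the items whose pair contains $(i,j)$.

Each buyer's own bundles are disjoint, so $d=1$. Bundles of different buyers are disjoint exactly when they belong to the same project. Also $k=(h^2-1)(h-1)<h^3$ and $m<h^6$.

Values are additive over needs. The weights $t_{ij}\in\{1,\dots,h\}$ are independent, with $\Pr[t_{ij}\ge x]=1/x$ for $x=1,\dots,h$. Their mean is $\mu=\sum_{x=1}^h1/x\ge\ln h\ge4$, and their second moment is at most $2h$.

**A randomized mechanism.** We use the gain from bundling equal-revenue values [16]. Offer each buyer a ticket at price $\mu/2$. Then draw one project $j$ uniformly and give $T_{ij}$ to each ticket holder $i$. This is feasible, and it is truthful in expectation over the draw.

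A ticket is worth $\frac1h\sum_jt_{ij}$, which has mean $\mu$ and variance at most $2$. By Chebyshev's inequality, each buyer accepts with probability at least $1-8/\mu^2\ge1/2$. Thus
$$\mathrm{OPT}\ge\tfrac14n\ln h.$$

**Deterministic mechanisms.** Fix a deterministic truthful mechanism. Let $A_i(t)$ be the set of projects $j$ for which buyer $i$ receives all of $T_{ij}$. Either at most one $A_i$ is nonempty, or all nonempty $A_i$ equal the same singleton.

A buyer with $A_i=\emptyset$ pays at most zero. At most one buyer has $|A_i|\ge2$, and she pays at most $h^2$. We bound the remaining payments one coordinate at a time, as in the copies argument of [10].

Fix $i$, $j$ and all signals except $t_{ij}$. Suppose some value $x$ of $t_{ij}$ gives $A_i=\{j\}$. By truthfulness, all such values have the same payment $p$. By individual rationality, they are all at least $p$. Their contribution to the conditional expected payment is therefore at most $1$.

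Moreover, $j\in A_i$ when $t_{ij}=h$. For $x<h$ this follows by adding the two incentive constraints between $x$ and $h$. Since $\Pr[t_{ij}=h]=1/h$, averaging over the other signals gives
$$\mathbb E\big[\text{payment}_i\cdot\mathbf 1_{A_i=\{j\}}\big]\le h\Pr[t_{ij}=h,\ j\in A_i].$$

Let $N_j=|\{i:t_{ij}=h\}|$. By feasibility, at most $\max\{h,N_1,\dots,N_h\}$ pairs $(i,j)$ have both $t_{ij}=h$ and $j\in A_i$. Each $N_j$ has mean $h$ and variance at most $h$, so
$$\mathbb E\max\{h,N_1,\dots,N_h\}\le h+\Big(\sum_j\operatorname{Var}N_j\Big)^{1/2}\le2h.$$
The total revenue is at most $h^2+2h^2=3n\le12\,\mathrm{OPT}/\ln h$. ∎

## 8. Proof of Theorem 4

An MPPH valuation [6] of directed rank $k$ has the form
$$v(t,S)=\sum_{j\in S}t_j\Big(1+\max_\ell\sum_{T\subseteq S\setminus\{j\}}\eta^\ell_{jT}\Big).$$
The $t_j$ are independent. The boosts $\eta^\ell_{jT}\ge0$ are public and vanish for $|T|>k$. We adapt the lottery construction of Briest, Chawla, Kleinberg and Weinberg [4].

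**The instance.** Let $k\ge2$, $s=\lceil16\ln k\rceil$ and $D=[s]\times[4]$. There are sets $A_1,\dots,A_k\subseteq D$ of size $s$ whose pairwise intersections have size at most $s/2$. Indeed, take the graphs of independent random functions $[s]\to[4]$. By Hoeffding's inequality a given pair fails with probability at most $\exp(-s/8)\le k^{-2}$, so a union bound applies.

The items are $k$ *keys*, indexed by $[k]$, and the elements of $D$. Items in $D$ have base value zero. Key $j$ is *active* independently with probability $4^{-j}/k$. Its base value is $t_j=4^{j-k}\le1$ if it is active, and zero otherwise.

For $\ell\in A_j$ and $T=([k]\setminus\{j\})\cup\{\ell\}$, put $\eta^\ell_{jT}=4^k-1$. All other boosts vanish. An active key $j$ thus contributes $4^j$ to a bundle that contains all keys and meets $A_j$. It contributes at most $1$ to any other bundle.

**Lotteries.** For each $j$, offer all keys together with a uniformly random element of $A_j$, at price $4^{j-1}$.

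If only key $j$ is active, lottery $j$ gives utility $\frac34 4^j$. Every other lottery is worth at most $\frac12(4^j+1)$, which is smaller. Only key $j$ is active with probability at least $\frac23\cdot4^{-j}/k$. Summing over $j$ gives $\mathrm{OPT}\ge1/6$.

**Deterministic menus.** As in Lemma 2, assume that prices are nonnegative. Some key is active with probability at most $1/(3k)$. We split the revenue into three parts.

- Types with at least two active keys contribute at most their expected value, which is at most $\sum_j4^j\cdot\frac{4^{-j}}k\cdot\frac1{3k}=\frac1{3k}$.
- Types with one active key who do not obtain its boost pay at most $1$. They contribute at most $1/(3k)$.
- A type with one active key $j$ who obtains its boost receives $[k]\cup\{\ell\}$, and possibly more, for some $\ell\in A_j$. She pays the least price $p_\ell$ of an offered bundle containing this set, and $p_\ell\le4^j$. For each $\ell$, these types contribute at most
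$$p_\ell\sum_{j:\,4^j\ge p_\ell}\frac{4^{-j}}k\le\frac4{3k}.$$

The total is at most $(2+4|D|)/(3k)=O(\log k/k)$. ∎

## 9. Limitations and open problems

The results are about revenue, and no polynomial-time implementation is claimed. The VCG mechanism maximizes welfare exactly, and the menus in Theorem 2 may be exponentially large. Whether static item prices give a constant factor for subadditive buyers remains open even for welfare [20].

For $k\ge2$ and functions $f_i$ that are not XOS, our bound is logarithmic in $\min\{n,m\}$ rather than in $k$. Theorem 3 also leaves open whether dominant-strategy mechanisms that are truthful only in expectation achieve a constant factor for many buyers with arbitrary complements.

## References

1. S. Alaei. Bayesian combinatorial auctions: expanding single buyer mechanisms to many buyers. FOCS 2011.
2. M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
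3. K. Banihashem, M. Hajiaghayi, D. Kowalski, P. Krysta, J. Olkowski. Power of posted-price mechanisms for prophet inequalities. SODA 2024.
4. P. Briest, S. Chawla, R. Kleinberg, S. M. Weinberg. Pricing randomized allocations. SODA 2010.
5. Y. Cai, Z. Chen, J. Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. FOCS 2023; arXiv:2310.07977.
6. Y. Cai, N. Devanur, K. Goldner, R. P. McAfee. Simple and approximately optimal pricing for proportional complementarities. arXiv:1909.00788, 2019.
7. Y. Cai, N. Devanur, S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.
8. Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017; arXiv:1611.06910.
9. S. Chawla, J. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.
10. S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010.
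11. S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.
12. J. Correa, A. Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC 2023.
13. P. Dütting, T. Kesselheim, B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
14. A. Eden, M. Feldman, O. Friedler, I. Talgam-Cohen, S. M. Weinberg. A simple and approximately optimal mechanism for a buyer with complements. EC 2017; arXiv:1612.04746.
15. M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
16. S. Hart, N. Nisan. Approximate revenue maximization with multiple items. Journal of Economic Theory, 2017.
17. J. Hoffmann-Jørgensen. Sums of independent Banach space valued random variables. Studia Mathematica, 1974.
18. T. Kroll, C. MacRury, R. Reiffenhäuser, S. M. Sundaram. An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.
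19. X. Li, A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. PNAS, 2013.
20. C. MacRury, R. Neogi, K. Pashkovich, S. Singla, S. M. Sundaram, C. Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.
21. A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.
22. A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.
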